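\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\Oh}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem*{known}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Equations of curves on general hypersurfaces]{Equations of curves on
general hypersurfaces and a conjecture of Griffiths--Harris}
\author{Claude}
\date{Autonomous unpublished manuscript}

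\begin{abstract}
We prove that the equation of a general hypersurface $X\subset\bbP^{n+1}$ of
degree $d\geq 2n$ is a minimal generator of the ideal of every curve on $X$.
Nothing is assumed about the curve, and the bound on $d$ is optimal. For $n=3$
this contains the theorem that arithmetically Gorenstein curves on $X$ are
complete intersections. The smooth hypersurfaces for which the statement fails
have codimension exactly $d-2n+1$, and for $d\geq 2n+2$ those containing a
line form the only component of this codimension.
\end{abstract}
\maketitle

\section{Introduction}
The ground field is $\bbC$. A property holds for a \emph{general} member of a
family if it holds on a dense Zariski open subset. Throughout, $n\geq2$ and
$d\geq2$ are integers, $S=\bbC[x_0,\dots,x_{n+1}]$, and $\m\subset S$ is the
irrelevant ideal. We write $I_Z$ for the saturated ideal of a closed subscheme
$Z\subset\bbP^{n+1}$.

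By the Noether--Lefschetz theorem, all curves on a very general surface of
degree at least $4$ in $\bbP^3$ are cut out by other surfaces. Griffiths and
Harris \cite{GH} conjectured the analogue in one more dimension: every curve
on a very general hypersurface $X\subset\bbP^4$ of degree at least $6$ should
be the intersection of $X$ with a surface. Voisin \cite{V1} disproved this.

The conjecture does hold for a restricted class of curves. A vector bundle $E$
on $X$ is \emph{arithmetically Cohen--Macaulay} (ACM) if $\HH^i(X,E(j))=0$ for
$0<i<\dim X$ and all $j$. A curve on a threefold hypersurface is
\emph{arithmetically Gorenstein} if it is the zero scheme of a section of an
ACM bundle of rank two.

\begin{known}[Ravindra \cite{Ra}; Mohan Kumar--Rao--Ravindra \cite{MPR2}]
On a general hypersurface of degree at least $6$ in $\bbP^4$, every ACM bundle
of rank two splits. Equivalently, every arithmetically Gorenstein curve on it
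is a complete intersection.
\end{known}

We show that this is a special case of a theorem about \emph{all} curves, on
hypersurfaces of any dimension. Suppose that $X=\{f=0\}$ has degree $d$, and
that the curve $C$ is the intersection of $X$ with an integral surface. A form
of degree less than $d$ which vanishes on $C$ then vanishes on the surface. So
$f\notin\m I_C$; that is, $f$ is a \emph{minimal generator} of $I_C$. Our main
result says that this consequence of the Griffiths--Harris conjecture is true
without exception.

\begin{thm}\label{main}
Let $X=\{f=0\}\subset\bbP^{n+1}$ be a general hypersurface of degree
$d\geq2n$. Then $f$ is a minimal generator of $I_Z$ for every closed subscheme
$Z\subset X$ of positive dimension.

Equivalently, if $f=\sum a_ib_i$ with any number of terms, where the $a_i$ and
$b_i$ are forms of positive degree, then the $b_i$ have only finitely many
common zeros in $\bbP^{n+1}$.
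\end{thm}

Neither numerical hypothesis can be weakened. For $d\leq2n-1$ every
hypersurface contains a line $L$, and then $f\in\m I_L$. For any $d$ and any
point $p\in X$ we have $f\in\m I_p$.

Theorem \ref{main} has a consequence for ACM bundles of arbitrary rank. Its
last assertion, for $n=3$, is the theorem quoted above.

\begin{cor}\label{acm}
Let $X$ be as in Theorem \ref{main} and let $E$ be an ACM bundle on $X$. Then
every homogeneous minimal generator of $\bigoplus_j\HH^0(X,E(j))$ has only
finitely many zeros. If $E$ has rank less than $n$, it is a sum of line
bundles.
\end{cor}

We also measure the set of hypersurfaces for which Theorem \ref{main} fails.
For $1\leq k\leq n$, put
\[
\sE_{n,k}=\{f\in S_d:\ \{f=0\}\text{ is smooth and } f\in\m I_Z
\text{ for some $Z$ with }\dim Z\geq k\}.
\]
This set is constructible. By its components we mean the irreducible
components of its closure in $S_d$.

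\begin{thm}\label{locus}
Let $d\geq2n$. Then $\sE_{n,1}$ has codimension exactly $d-2n+1$, and the
hypersurfaces containing a line form a component of this codimension. Every
other component has codimension at least $\lfloor 3d/2\rfloor-3n+1$. In
particular, the component of largest dimension is unique if $d\geq2n+2$.
\end{thm}

\begin{thm}\label{higher}
Let $1\leq k\leq n$.
\begin{itemize}
\item[a)] Every component of $\sE_{n,k}$ has codimension at least
$kd-2(n-k)-1$.
\item[b)] If $2k\leq n$ and $d\geq(n+2)^2$, the hypersurfaces containing a
$k$-plane form a component of $\sE_{n,k}$, and it is the only component of
codimension at most $\binom{d+k}{k}$.
\end{itemize}
\end{thm}

By part a) and Lemma \ref{bundles} below, ACM bundles of rank $r<n$ on a
general hypersurface split as soon as $(n-r)d\geq2r+2$. For $r=2$ and $n\geq4$
this includes all $d\geq3$, as in \cite{MPR1}. Theorem \ref{ambient} extends
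Theorem \ref{main} to hypersurface sections of any smooth projective variety.

Here is the idea of the proof of Theorem \ref{main}. The differential $\dd f$
is a section of $\Omega^1_{\bbP^{n+1}}(d)|_X$ which does not extend to
$\bbP^{n+1}$. If $f\in\m I_C$, however, its restriction to $C$ does extend.
Consequently the tangent bundle of the universal hypersurface, restricted to
$C$, is the restriction of a bundle $\sK$ defined on all of $\bbP^{n+1}$. When
$C$ moves with $X$, integration of $(1,1)$-classes over $C$ factors through
the first cohomology of an exterior power of $\sK^\vee$. For $d\geq2n$ this
group is zero, so $C$ would have degree zero. For Theorem \ref{locus} we
compare the resulting codimension bounds in consecutive dimensions.

\subsection*{Comparison with earlier results}
Earlier results in this direction restrict the subscheme. For curves of degree
at most $2d-1$ on threefolds, Wu \cite{Wu2} obtained the stronger conclusion
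that the smooth ones are plane sections. Complete intersections were treated
by Szab\'o \cite{Sz}. For them Theorem \ref{main} says that $f$ is not a sum
of $n$ products, which is also part of the determination of the generic
strength of a form in \cite{BBOV}. Theorem \ref{main} allows any number of
products and bounds the height of the ideal $(b_i)$. For $n=2$, Theorems
\ref{main} and \ref{locus} are weak forms of the explicit Noether--Lefschetz
theorems of Green and Voisin \cite{G1,G2,V2,V3}. For $n=2k$, Theorem
\ref{higher} b) should be compared with Otwinowska's asymptotic results on
Hodge loci \cite{Ot}.

The splitting of ACM bundles of small rank is the subject of a conjecture of
Buchweitz--Greuel--Schreyer \cite{BGS}. Ravindra and Tripathi \cite{RT} proved
splitting in rank three on general fourfolds of every degree $d\geq3$, which
is a better range of degrees than ours in that case. For Ulrich bundles, a
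lower bound on the rank which is linear in $n$ is given in \cite{LRT}.

The proof in \cite{Ra} refines Wu's criterion \cite{Wu1} for the non-vanishing
of an infinitesimal invariant. Its key step shows that
$\HH^1(X,\Omega^2_{\bbP^4}(d)|_X)$ restricts to zero on the curve, by means of
the resolution of the rank two bundle. Lemma \ref{extend} replaces that step
and needs no bundle. The use of the tangent bundle of the universal
hypersurface together with Koszul vanishing goes back to Ein \cite{Ein}, Green
\cite{G4} and Nori \cite{No}. The passage from zero loci of minimal generators
to bounds on the rank follows Evans--Griffith \cite{EG}. Adding a variable to
compare codimensions is in the spirit of Riedl--Yang \cite{RY}.

\begin{remark}
Our results are optimal for curves, but we do not claim that Theorem
\ref{higher} a) is optimal for $k\geq2$. One may hope that $\sE_{n,k}$ is
dense only when every hypersurface contains a $k$-plane; we prove this for
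$k=1$. We also do not know whether a curve on $X$ as in Theorem \ref{main} can
be cut out merely set-theoretically by forms of degree less than $d$.
\end{remark}

\section{Preliminaries}
\subsection{Reductions}
The first lemma reduces Corollary \ref{acm} to Theorem \ref{main}.

\begin{lemma}\label{bundles}
Let $X=\{f=0\}$ be smooth, with $f\notin\sE_{n,k}$. Let $E$ be an ACM bundle
of rank $r$ on $X$, and put $\Gamma=\bigoplus_j\HH^0(X,E(j))$.
\begin{itemize}
\item[a)] The zero locus of any homogeneous $s\in\Gamma\setminus\m\Gamma$ has
dimension less than $k$.
\item[b)] If $r\leq n-k$, then $E$ is a sum of line bundles.
\end{itemize}
\end{lemma}

\begin{proof}
a) As $E$ is ACM, $\Gamma$ has a minimal graded free resolution
$0\to F_1\xrightarrow{\Phi}F_0\to\Gamma\to0$ over $S$. We may assume that the
first basis vector $e_1$ of $F_0$ maps to $s$. Since $f\Gamma=0$, there is a
map $\Psi:F_0\to F_1(d)$ with $\Phi\Psi=f\cdot\mathrm{id}$ and
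$\Psi\Phi=f\cdot\mathrm{id}$. It induces a map $\Gamma\to(F_1/fF_1)(d)$, and
thus a map of vector bundles on $X$, which sends $s$ to $\Psi e_1$. So the
entries $b_i$ of $\Psi e_1$ vanish on the zero locus $Z$ of $s$. The entries
of $\Phi$ lie in $\m$, whence $f=\sum_i\Phi_{1i}b_i\in\m I_Z$. Therefore
$\dim Z<k$.

b) Let $s_1,\dots,s_m$ be minimal generators of $\Gamma$, of degrees
$a_1,\dots,a_m$. If $E$ does not split, then $m>r$. Fix a point $p\in X$ and a
linear form $\ell$ with $\ell(p)\neq0$. There is a non-trivial relation
$\sum v_i(s_i/\ell^{a_i})(p)=0$ with $v_i\in\bbC$. Let $a$ be the largest
$a_i$ for which $v_i\neq0$. Then $s=\sum v_i\ell^{a-a_i}s_i$ is a homogeneous
element of $\Gamma\setminus\m\Gamma$ vanishing at $p$. Its zero locus is
non-empty, so it has dimension at least $n-r\geq k$. This contradicts a).
\end{proof}

Next we put the subschemes $Z$ into a family. A form $f\in S_d$ lies in
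$\m I_Z$ exactly when $f=\sum x_ib_i$ with all $b_i\in(I_Z)_{d-1}$. The tuples
$(b_i)\in S_{d-1}^{\,n+2}$ whose common zero locus has dimension at least $k$
form a closed set. Hence $\sE_{n,k}$ is constructible. It is stable under the
connected group $\GL_{n+2}$, and so is each of its components.

We call an irreducible, closed, $\GL_{n+2}$-stable subvariety
$\Sigma\subset S_d$ a \emph{$k$-exceptional family} if its general point lies
in $\sE_{n,k}$. Thus the components of $\sE_{n,k}$ are $k$-exceptional
families. At a general $f\in\Sigma$, the tangent space $W=T_f\Sigma\subset S_d$
contains all the forms $x_j\,\partial f/\partial x_i$. In particular $f\in W$,
and $W$ is base point free because $\{f=0\}$ is smooth.

\begin{lemma}\label{family}
Let $\Sigma$ be a $k$-exceptional family. There exist an \'etale map
$t\mapsto f_t$ from a non-empty variety $T$ to the smooth locus of $\Sigma$, a
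smooth projective morphism $\sZ\to T$ of relative dimension $k$, and a
morphism $\nu:\sZ\to\bbP^{n+1}$, such that for all $t\in T$ the variety
$Z_t=\nu(\sZ_t)$ has dimension $k$ and $f_t\in\m I_{Z_t}$.
\end{lemma}

\begin{proof}
Over an algebraic closure of $\bbC(\Sigma)$, the generic point of $\Sigma$ can
be written as $\sum x_ib_i$, with the $b_i$ vanishing on an integral variety
of dimension $k$. Choose a resolution of singularities of this variety. These
data are defined over a finite extension of $\bbC(\Sigma)$. Spread them out
over a model $T$ of this extension and shrink $T$.
\end{proof}

\subsection{Two theorems of Green}
For a base point free subspace $W\subset S_d$, define a vector bundle $M_W$ on
$\bbP^{n+1}$ by
\[
0\to M_W\to W\otimes\Oh\to\Oh(d)\to0.
\]
For $j\geq1$ there are exact sequences
\begin{equation}\label{koszul}
0\to\wedge^jM_W\to\wedge^jW\otimes\Oh\to(\wedge^{j-1}M_W)(d)\to0.
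\end{equation}

\begin{thm}[Green]\label{green}
Let $W\subset S_d$ be a subspace of codimension $\gamma$.
\begin{itemize}
\item[a)] {\rm(\cite{G1})} If $W$ is base point free, $p\geq0$ and
$t\geq p+\gamma$, then the Koszul complex
\[
\wedge^{p+1}W\otimes S_t\to\wedge^pW\otimes S_{t+d}\to
\wedge^{p-1}W\otimes S_{t+2d}
\]
is exact in the middle. Equivalently, by \eqref{koszul},
$\HH^1((\wedge^{p+1}M_W)(t))=0$.
\item[b)] {\rm(\cite{G3})} If $\gamma\leq\binom{d+j}{j}$ for some $j\geq1$,
then the restriction of $W$ to a general hyperplane has codimension at most
$\binom{d+j-1}{j-1}$ among the forms of degree $d$ on that hyperplane.
\end{itemize}
\end{thm}

Part b) will be used only for Theorem \ref{higher} b).

\section{Proof of Theorem \ref{main}}
Let $\Sigma$ be a $k$-exceptional family, and take $T$, $\sZ$ and $\nu$ as in
Lemma \ref{family}. Fix a general point $0\in T$. Put $f=f_0$, $X=\{f=0\}$,
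$Z=Z_0$ and $Y=\bbP^{n+1}$. We identify the tangent space of $T$ at $0$ with
$W=T_f\Sigma$.

\subsection{Step 1: Extending the differential of $f$}
Let $\dd f\in\HH^0(X,\Omega^1_Y(d)|_X)$ be the section which defines the map
from $T_Y|_X$ to the normal bundle $\Oh_X(d)$.

\begin{lemma}\label{extend}
There is a section $\alpha\in\HH^0(Y,\Omega^1_Y(d))$ which agrees with $\dd f$
as a section of $\Omega^1_Y(d)|_Z$.
\end{lemma}

\begin{proof}
Write $f=\sum x_ib_i$ with $b_i\in(I_Z)_{d-1}$, and set
\[
\alpha=\sum_i\Big(\frac{\partial f}{\partial x_i}-d\cdot b_i\Big)\,\dd x_i .
\]
By Euler's formula, $\sum x_i(\partial f/\partial x_i-d\cdot b_i)=0$. So
$\alpha$ is a global section of $\Omega^1_Y(d)$. It agrees with $\dd f$ along
$Z$, because the $b_i$ vanish there.
\end{proof}

\subsection{Step 2: A non-vanishing criterion}

\begin{prop}\label{criterion}
For some $j$ with $0\leq j\leq n-k$,
\[
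\HH^k\big(Y,\Omega_Y^{k+1+j}\otimes\wedge^jM_W\otimes\Oh_Y(d)\big)\neq0.
\]
\end{prop}

\begin{proof}
Let $\sV=T_Y\oplus(W\otimes\Oh_Y)$, and let $\sK$ be the kernel of
\[
\sV\to\Oh_Y(d),\qquad(v,g)\mapsto\alpha(v)+g.
\]
As $W$ is base point free, $\sK$ is a vector bundle on $Y$, and projection to
the first summand gives an exact sequence
\begin{equation}\label{K}
0\to M_W\to\sK\to T_Y\to0.
\end{equation}

Let $\nu_0$ be the restriction of $\nu$ to the fibre $\sZ_0$, and let
$\sT=T_{\sZ}|_{\sZ_0}$. Since $\sZ\to T$ is smooth, we have
\begin{equation}\label{T}
0\to T_{\sZ_0}\to\sT\to W\otimes\Oh_{\sZ_0}\to0.
\end{equation}
The differential of $\sZ\to Y\times T$ is a map $\sT\to\nu_0^*\sV$. We claim
that its image lies in $\nu_0^*\sK$. Indeed, the section $(y,t)\mapsto f_t(y)$
vanishes on the image of $\sZ$. Its derivative at a point $(y,0)$ with
$y\in Z$ is $(v,g)\mapsto\dd f(v)+g(y)$, and $\dd f(v)=\alpha(v)$ by Lemma
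\ref{extend}. This proves the claim.

Put $w=\dim W$ and fix a generator $e$ of $\wedge^wW^\vee$. By \eqref{T}, it
identifies $\wedge^{k+w}\sT^\vee$ with $\Omega^k_{\sZ_0}$. Consider the maps
of sheaves on $Y$
\[
\Omega^k_Y\xrightarrow{\ \wedge e\ }\wedge^{k+w}\sV^\vee\longrightarrow
\wedge^{k+w}\sK^\vee\longrightarrow\nu_{0*}\wedge^{k+w}\sT^\vee
=\nu_{0*}\Omega^k_{\sZ_0}.
\]
Their composite is the ordinary pull-back of $k$-forms. Hence
\[
\nu_0^*:\HH^k(Y,\Omega_Y^k)\to\HH^k(\sZ_0,\Omega^k_{\sZ_0})
\]
factors through $\HH^k(Y,\wedge^{k+w}\sK^\vee)$. If $h$ is the hyperplane
class, then $\int_{\sZ_0}\nu_0^*h^k>0$, because $Z$ has dimension $k$. It
follows that $\HH^k(Y,\wedge^{k+w}\sK^\vee)\neq0$.

By \eqref{K}, the bundle $\wedge^{k+w}\sK^\vee$ has a filtration with graded
pieces $\Omega^a_Y\otimes\wedge^{k+w-a}M_W^\vee$. Since $M_W$ has rank $w-1$,
such a piece is zero unless $a=k+1+j$ with $0\leq j\leq n-k$. Since
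$\det M_W=\Oh_Y(-d)$, we have
\[
\wedge^{w-1-j}M_W^\vee\cong\wedge^jM_W\otimes\Oh_Y(d).
\]
At least one graded piece has non-zero $\HH^k$, which is the assertion.
\end{proof}

\subsection{Step 3: The vanishing}

\begin{lemma}\label{vanish}
Let $W\subset S_d$ be base point free of codimension
$\gamma\leq kd-2(n-k)-2$. Then
\[
\HH^k\big(\bbP^{n+1},\Omega^{k+1+j}\otimes\wedge^jM_W\otimes\Oh(d)\big)=0
\qquad\text{for }0\leq j\leq n-k.
\]
\end{lemma}

\begin{proof}
The Koszul complex on $x_0,\dots,x_{n+1}$ gives a left resolution of
$\Omega^a$ whose $i$-th term is a sum of copies of $\Oh(-a-1-i)$, for
$0\leq i\leq n+1-a$. Take $a=k+1+j$ and put $q=k+i$. It suffices to prove that
\begin{equation}\label{needed}
\HH^q\big((\wedge^jM_W)(d-q-j-2)\big)=0\qquad\text{for }k\leq q\leq n-j.
\end{equation}
Line bundles on $\bbP^{n+1}$ have no cohomology in degrees $1,\dots,n$. So for
$2\leq q\leq n$, $j\geq1$ and every $t$, sequence \eqref{koszul} gives
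\[
\HH^q\big((\wedge^jM_W)(t)\big)\cong\HH^{q-1}\big((\wedge^{j-1}M_W)(t+d)\big).
\]
If $j<q$, repeated use of this identifies the group in \eqref{needed} with
$\HH^{q-j}$ of a line bundle, which is zero. If $j\geq q$, it identifies the
group with
\[
\HH^1\big((\wedge^{j-q+1}M_W)(qd-q-j-2)\big).
\]
By Theorem \ref{green} a), this vanishes when $qd-q-j-2\geq j-q+\gamma$, that
is, when $\gamma\leq qd-2j-2$. The last inequality holds because $q\geq k$ and
$j\leq n-k$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{higher} a), Theorem \ref{main} and
Corollary \ref{acm}]
We have $\codim W=\codim\Sigma$. So Proposition \ref{criterion} and Lemma
\ref{vanish} show that every $k$-exceptional family satisfies
\begin{equation}\label{bound}
\codim\Sigma\geq kd-2(n-k)-1.
\end{equation}
This proves Theorem \ref{higher} a). For $k=1$ the right hand side is
$d-2n+1$, which is positive when $d\geq2n$. Thus a general $f$ lies outside
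$\sE_{n,1}$, which is Theorem \ref{main}. Corollary \ref{acm} follows by Lemma
\ref{bundles}.
\end{proof}

Steps 1 and 2 used nothing special about $Y$, and this gives the following
extension.

\begin{thm}\label{ambient}
Let $Y\subset\bbP^N$ be a smooth projective variety of dimension $n+1$, and
suppose that all the sheaves $\Omega^a_Y$ are $\rho$-regular in the sense of
Castelnuovo--Mumford. Let $f$ be a general form of degree $d\geq\rho+n-2$ on
$\bbP^N$. Then $f$ is a minimal generator of the ideal in $\bbP^N$ of every
closed subscheme of $Y\cap\{f=0\}$ of positive dimension.
\end{thm}

\begin{proof}
The forms violating the conclusion again make up a constructible set. Suppose
that it is dense. The proof of Lemma \ref{family}, with $\Sigma$ the space of
all forms of degree $d$ on $\bbP^N$, gives a family of curves $\nu:\sZ\to Y$.
Restrict the form $\alpha$ of Lemma \ref{extend} and the bundle $M=M_W$ from
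$\bbP^N$ to $Y$; here $W=\Sigma$. The proof of Proposition \ref{criterion}
then gives $\HH^1(Y,\Omega_Y^{2+j}\otimes\wedge^jM\otimes\Oh(d))\neq0$ for
some $j\leq n-1$.

The defining sequence of $M$ shows that it is $1$-regular on $\bbP^N$.
Regularity is subadditive under tensor product with a vector bundle
\cite[Proposition 1.8.9]{La}, and $\wedge^jM$ is a summand of $M^{\otimes j}$.
So $\Omega_Y^{2+j}\otimes\wedge^jM$ is $(\rho+j)$-regular. As
$d\geq\rho+j-1$, the group above vanishes, a contradiction.
\end{proof}

\section{The largest components}
\subsection{Hypersurfaces containing a line}
For a line $L$, write $B_j=\HH^0(L,\Oh_L(j))$. When $L$ is given, we choose
coordinates in which $L=\{x_1=\dots=x_n=0\}$.

\begin{lemma}\label{binary}
Let $Q\subset B_d$ be a linear subspace and let $U\subset B_{d-1}$ be an
affine subspace with $\dim U>\dim Q$. Then $\dim(Q+gB_1)=\dim Q+2$ for general
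$g\in U$.
\end{lemma}

\begin{proof}
The equality fails exactly when $\ell g\in Q$ for some non-zero $\ell\in B_1$.
A non-zero binary form has finitely many linear factors up to scalars. So
these $g$ form a closed cone of dimension at most $\dim Q$, which cannot
contain $U$.
\end{proof}

Let $\Lambda=\GL_{n+2}\cdot(I_L)_d$ be the irreducible variety of forms
vanishing on some line. A general $f=\sum_{i=1}^nx_ig_i\in(I_L)_d$ is smooth
away from $L$ by Bertini's theorem. It is smooth along $L$ because the $g_i$
have no common zero there. So $\Lambda$ is a $1$-exceptional family. The image
of the differential of $\GL_{n+2}\times(I_L)_d\to S_d$ at $(1,f)$ contains
$(I_L)_d+\sum g_iS_1$. For $d\geq2n$, Lemma \ref{binary} shows that this space
has codimension $d+1-2n$. Together with \eqref{bound}, this gives
\begin{equation}\label{lines}
\codim\Lambda=d-2n+1,
\end{equation}
and shows that $\Lambda$ is a component of $\sE_{n,1}$.

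The next lemma recognises $\Lambda$ from its tangent spaces.

\begin{lemma}\label{contact}
Let $d\geq2n+2$ and let $\Sigma$ be a $1$-exceptional family. Suppose that for
general $f\in\Sigma$ there is a line $L$ with $(I_L)_d\subset T_f\Sigma$. Then
$\Sigma\subset\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{bound}, $\Sigma$ is a proper cone in $S_d$. Let
$N\subset S_d\times S_d^\vee$ be its conormal variety, that is, the closure of
the set of pairs $(f,\lambda)$ with $f$ a smooth point of $\Sigma$ and
$\lambda(T_f\Sigma)=0$. Let $\Sigma^\vee$ be the closure of its image in
$S_d^\vee$. By the biduality theorem \cite[Chapter 1]{GKZ}, the fibre of $N$
over a smooth point $\lambda$ of $\Sigma^\vee$ is the annihilator of
$T_\lambda\Sigma^\vee$.

For $\mu\in S_d^\vee$ put $K_\mu=\{\ell\in S_1:\mu(\ell S_{d-1})=0\}$. By
hypothesis and semicontinuity, $\codim K_\mu\leq2$ for all
$\mu\in\Sigma^\vee$. Take a general $(f,\lambda)\in N$, and a line $L$ as in
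the statement. The functional $\lambda$ is not a multiple of evaluation at a
point, since $T_f\Sigma$ is base point free. Therefore $K_\lambda=(I_L)_1$,
and the spaces $K_\mu$ form a vector bundle on $\Sigma^\vee$ near $\lambda$.

Identify $B_{d-1}$ with the forms of degree $d-1$ in $x_0,x_{n+1}$, and set
\[
U=\{g\in B_{d-1}:\lambda(x_0g)=\lambda(x_{n+1}g)=0\}.
\]
Then $\dim U\geq d-2$ and $\lambda(S_1U)=0$. Let $\lambda_s$ be an arc in
$\Sigma^\vee$ with $\lambda_0=\lambda$. For $1\leq i\leq n$, extend $x_i$ to
an arc $x_i(s)\in K_{\lambda_s}$. Differentiating the identity
$\lambda_s(x_i(s)g)=0$ at $s=0$ gives
\[
\dot\lambda(x_ig)=-\lambda(\dot x_ig)=0\qquad\text{for }g\in U.
\]
So $x_iU$ annihilates $T_\lambda\Sigma^\vee$. By biduality,
$(f',\lambda)\in N$ for every
\[
f'=f+x_1g_1+\dots+x_ng_n,\qquad g_i\in U.
\]

Take the $g_i$ general. Then $f'$, like $f$, lies in a dense open subset of
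the smooth locus of $\Sigma$ on which the hypothesis holds. Thus
$W'=T_{f'}\Sigma$ contains $(I_{L'})_d$ for some line $L'$. Since
$\lambda(W')=0$, we have $L'=L$. Now $W'$ contains $f'$ and
$S_1\cdot\partial f'/\partial x_i$. So its image in $B_d$ contains
\[
\bbC\cdot f|_L+\sum_{i=1}^n\Big(\frac{\partial f}{\partial x_i}\Big|_L+g_i\Big)B_1.
\]
Suppose that $f|_L\neq0$. As $2n-1<d-2\leq\dim U$, we can apply Lemma
\ref{binary} $n$ times, and the displayed space has dimension $2n+1$. Then
$\codim\Sigma=\codim W'\leq d-2n$, contrary to \eqref{bound}. Hence $f$
vanishes on $L$.
\end{proof}

\subsection{Adding a variable}
We use the classification of spaces of matrices of rank at most two
\cite[Theorem 1.1]{EH}, in the following form. Let $\mathcal M\subset\Hom(V,A)$
be a linear space of maps of rank at most two whose images span $A$. Then one
of the following holds.
\begin{itemize}
\item[(i)] There are subspaces $K\subset V$ and $A'\subset A$ with
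$\codim K+\dim A'\leq2$ and $\mathcal M(K)\subset A'$.
\item[(ii)] The common kernel $K$ of the maps has codimension $3$, and
$\dim A=3$. In suitable bases of $V/K$ and $A$, the space $\mathcal M$ consists
of the skew-symmetric matrices.
\end{itemize}

\begin{lemma}\label{rank}
Let $W\subset S_d$ have codimension at least $3$, and suppose that $W$ does
not contain $(I_L)_d$ for any line $L$. Then multiplication by some
$g\in S_{d-1}$ induces a map $S_1\to S_d/W$ of rank at least $3$.
\end{lemma}

\begin{proof}
If not, the classification applies to these maps, with $V=S_1$ and $A=S_d/W$.

In case (i), $A/A'$ is a quotient of $(S/(K))_d$. If $\codim K\leq1$, this
forces $\dim A\leq2$. If $\codim K=2$, then $A'=0$ and $W$ contains $(I_L)_d$
for the line $L$ defined by $K$. Both possibilities are excluded.

In case (ii), there are linear forms $y_1,y_2,y_3$ spanning $S_1/K$ and a
basis $\lambda_1,\lambda_2,\lambda_3$ of $A^\vee$ such that
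$\lambda_i(y_jg)=-\lambda_j(y_ig)$ for all $g\in S_{d-1}$. For $u\in S_{d-2}$,
the expression $\lambda_i(y_jy_lu)$ is skew in $i,j$ and symmetric in $j,l$,
so it is zero. Also $\lambda_i(KS_{d-1})=0$. Hence every $\lambda_i$ is zero,
which is absurd.
\end{proof}

\begin{prop}\label{gap}
Let $d\geq2n$, and let $\Sigma$ be a $1$-exceptional family whose general
member contains no line. Then $\codim\Sigma\geq\lfloor3d/2\rfloor-3n+1$.
\end{prop}

\begin{proof}
Fix $d$ and use descending induction on $n$. If $d=2n$ or $d=2n+1$, the
assertion is \eqref{bound}. So let $d\geq2n+2$. Take a general $f\in\Sigma$
and put $W=T_f\Sigma$. By \eqref{bound} and Lemma \ref{contact}, $W$ satisfies
the hypotheses of Lemma \ref{rank}. Choose $g_0\in S_{d-1}$ as in that lemma.

Put $S'=S[y]$, and let $\Sigma'\subset S'_d$ be the closure of the image of
\[
\GL_{n+3}\times\Sigma\times S'_{d-1}\to S'_d,\qquad
(\sigma,u,g)\mapsto\sigma\cdot(u+yg).
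\]
The image of the differential of this map at $(1,f,g_0)$ contains $W$ and
$yS'_{d-1}$. It also contains the forms
$x_i\,\partial(f+yg_0)/\partial y=x_ig_0$. Hence
\begin{equation}\label{drop}
\codim\Sigma'\leq\codim\Sigma-3.
\end{equation}

We check that the induction hypothesis applies to $\Sigma'$. Let
$g\in S'_{d-1}$ be general, and put $X'=\{f+yg=0\}\subset\bbP^{n+2}$. This
hypersurface is smooth along its smooth hyperplane section $X=\{f=y=0\}$, and
it is smooth elsewhere by Bertini's theorem. Let $C\subset X$ be a curve with
$f\in\m I_C$. Since $y$ vanishes on $C$, the form $f+yg$ is not a minimal
generator of the ideal of $C$ in $\bbP^{n+2}$. So $f+yg\in\sE_{n+1,1}$.

Finally, $X$ contains no line, so a line on $X'$ would meet the hyperplane
$y=0$ in a single point, lying on $X$. Such lines in $\bbP^{n+2}$ form a
family of dimension $2n+1$. Each of them imposes $d>2n+1$ independent affine
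conditions on $g$. So $X'$ contains no line.

Thus $\codim\Sigma'\geq\lfloor3d/2\rfloor-3(n+1)+1$, and \eqref{drop}
completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{locus}]
The first two assertions are \eqref{bound} and \eqref{lines}. The general
member of any component other than $\Lambda$ contains no line, so Proposition
\ref{gap} applies to it. For $d\geq2n+2$ we have
$\lfloor3d/2\rfloor-3n+1>d-2n+1$.
\end{proof}

\subsection{Subschemes of higher dimension}

\begin{proof}[Proof of Theorem \ref{higher} b)]
Put $c=n+1-k$. Then $c\geq k+1$ and
\[
d\geq(c+k+1)^2\geq4c(k+1).
\]
Since $c\geq k+1$, a general form vanishing on a given $k$-plane is smooth. So
the forms vanishing on some $k$-plane make up a $k$-exceptional family, of
codimension at most $\binom{d+k}{k}$. It suffices to prove that
$\codim\Sigma>\binom{d+k}{k}$ for every $k$-exceptional family $\Sigma$ whose
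general member contains no $k$-plane.

Fix a linear subspace of $\bbP^{n+1}$ of codimension $k-1$, hence of dimension
$c+1$. Let $\overline\Sigma$ be the closure of the set of restrictions of
members of $\Sigma$ to this subspace. By Bertini's theorem and the
$\GL_{n+2}$-invariance of $\Sigma$, it is a $1$-exceptional family of
hypersurfaces of dimension $c$. Take a general $f\in\Sigma$, and put
$X=\{f=0\}$ and $W=T_f\Sigma$. Let $P$ be a general linear subspace of
dimension $c+1$. By invariance again, we may regard $f|_P$ as a general point
of $\overline\Sigma$. The tangent space of $\overline\Sigma$ there contains
$W|_P$.

Suppose first that the general member of $\overline\Sigma$ contains no line.
By Proposition \ref{gap} and the inequality $d\geq8c$,
\[
\codim W|_P\geq\lfloor3d/2\rfloor-3c+1>d+1.
\]
If we had $\codim W\leq\binom{d+k}{k}$, then $k-1$ applications of Theorem
\ref{green} b) would give $\codim W|_P\leq d+1$. This settles the first case.

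Suppose now that the general member of $\overline\Sigma$ contains a line. Over
an \'etale cover of a dense open subset of $\overline\Sigma$, such a line can
be chosen to vary algebraically. Differentiating, we find a line
$L\subset X\cap P$ such that $W|_L$ lies in the image of
\[
\dd f:\HH^0(L,N_{L/P})\to\HH^0(L,\Oh_L(d)).
\]
In particular $\dim W|_L\leq2c$. The lines $L\subset X$ satisfying this
inequality form a closed set, and one of its irreducible components, say $F$,
has a member in a general $P$. Containing a given line is a condition of
codimension $2k-2$ on $P$, so $\dim F\geq2k-2$.

Let $R\subset X$ be the irreducible variety swept out by the lines of $F$.
Suppose that $\dim R\leq k$. The lines of $F$ through a general point of $R$
would form a family of dimension at least $k-1$. They lie in the embedded
tangent space to $R$ at that point, so $R$ would be a $k$-plane. This is
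excluded, and hence $\dim R\geq k+1$.

Let $e\leq2c$ be the maximum of $\dim W|_L$ over $L\in F$, attained at $L_0$.
Choose a linear form $\ell$ which vanishes on $L_0$ at a single point, not a
ramification point of the linear series $W|_{L_0}$. The map
\[
W|_L\to\HH^0(L,\Oh_L(d))\big/\ell^e\HH^0(L,\Oh_L(d-e))
\]
is then bijective for $L=L_0$, and hence for general $L\in F$. So an element
of $W$ which is divisible by $\ell^{2c}$ vanishes on $R$. As $\ell\notin I_R$,
the kernel of the multiplication map $\ell^{2c}:S_{d-2c}\to S_d/W$ lies in
$I_R$. Therefore
\[
\codim W\geq\dim(S/I_R)_{d-2c}\geq\binom{d-2c+k+1}{k+1}.
\]
The ratio of the right hand side to $\binom{d+k}{k}$ is
\[
\frac{d-2c+k+1}{k+1}\prod_{i=1}^k\Big(1-\frac{2c}{d+i}\Big)
\geq3c\Big(1-\frac{2ck}{d}\Big)\geq\frac{3c}{2}>1 .
\]
This completes the proof.
\end{proof}

\end{document}
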